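# Mordell–Weil ranks determine an elliptic curve up to isogeny

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zarhin asked whether two abelian varieties over a number field $K$ must be isogenous if their ranks agree over every finite extension of $K$. We prove that they are $K$-isogenous whenever one of them is an elliptic curve. We also prove that they are $\bar K$-isogenous whenever all geometric simple factors of one of them have dimension at most two. The results are unconditional.

## 1. Introduction

Call abelian varieties $X,Y$ over a number field $K$ *rank-equivalent* if $\operatorname{rk}X(L)=\operatorname{rk}Y(L)$ for every finite extension $L/K$. Zarhin [ZP] asked whether rank-equivalent varieties are isogenous.

The best previous results replace ranks by Selmer groups. Mazur and Rubin [MR2] found non-isogenous elliptic curves whose $n$-Selmer groups, for a fixed $n$, agree for all quadratic twists over all number fields. Chiu [C, Theorem 1.8] proved that two elliptic curves are isogenous if their $p$-Selmer ranks agree over all finite extensions for almost all $p$. See [Zh] for related work. To my knowledge, the question itself was open even for elliptic curves over $\mathbf Q$.

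**Theorem 1.** *If an elliptic curve $E/K$ is rank-equivalent to an abelian variety $Y/K$, then $E$ and $Y$ are isogenous over $K$. Moreover, if $E,Y$ are elliptic curves that are not $K$-isogenous, there are a finite extension $L/K$ and a cyclic extension $L'/L$ of degree $2$ or $3$ with*
$$\operatorname{rk}E(L')>\operatorname{rk}E(L),\qquad Y(L')=Y(L).$$

A *superelliptic Jacobian* is the Jacobian of $y^p=f(x)$, where $p$ is prime and $f$ is monic and separable of degree $r\ge2$ prime to $p$.

**Theorem 2.** *Let $J/K$ be a superelliptic Jacobian and $Z/K$ an abelian variety with $\operatorname{Hom}_{\bar K}(J,Z)=0$. There are a finite extension $L/K$ and a cyclic extension $L'/L$ of degree $p$ with $\operatorname{rk}J(L')>\operatorname{rk}J(L)$ and $Z(L')=Z(L)$.*

**Corollary 3.** *If $X,Y$ are rank-equivalent, every simple superelliptic Jacobian over $\bar K$ has the same multiplicity in $X_{\bar K}$ and $Y_{\bar K}$, up to isogeny. In particular, $X_{\bar K}$ and $Y_{\bar K}$ are isogenous if all simple factors of $X_{\bar K}$ have dimension at most two.*

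Mazur and Rubin [MR3] also asked how much the set $\mathcal L(E)=\{K(P):P\in E(\bar K)\}$ determines about a curve. See [KY] for recent work on elliptic curves.

**Corollary 4.** *If $E,Y$ are elliptic curves over $K$ and $\mathcal L(E)\setminus\mathcal L(Y)$ is finite, then they are $K$-isogenous.*

We do not settle Zarhin's question for arbitrary abelian varieties.

**Method.** Our setup echoes the *false complex multiplication* of Bosman, Bruin, Dujella and Najman [BBDN]. On a fibre of a quotient map above a rational point, Galois conjugation is a deck transformation, and Weil restriction makes a Mordell–Weil group into a module over a larger ring. We use fibres of $y^p=f(x)$ over the $x$-line. A fibre supplies a new point on $J$, while the new points of any second variety are governed by a $\mathbf Z[\zeta_p]$-factor of its Weil restriction. We descend on that factor.

The main new step is to show that its whole $p^\infty$-Selmer group comes from the Kummer class of the point on $J$, and is therefore finite (Proposition 9). The required first descent uses Faltings heights and noncommutative rank.

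Combining descent with prime values of linear forms is due to Koymans and Pagano [KP]; see also [ABHS, Zy]. Lowering Selmer groups by auxiliary primes follows Mazur–Rubin [MR1] and, in §6, Klagsbrun [Kl].

## 2. Preliminaries

Fix a prime $p$ and a primitive $p$th root of unity $\zeta$. Put $\mathcal O=\mathbf Z[\zeta]$ and $\lambda=1-\zeta$. In §§2–6, number fields contain $\zeta$, and dimensions of finite vector spaces are over $\mathbf F_p$.

For a totally complex field $L$ and a finite set $S$ of finite places, let $O_S$ be the ring of $S$-integers. Put
$$W_v=L_v^\times/L_v^{\times p},\qquad W_S=\bigoplus_{v\in S}W_v .$$
These carry the nondegenerate Hilbert pairings $(\ ,\ )_v$ and $(\ ,\ )_S$, with values in $\mathbf F_p$. A *Lagrangian* is a subspace equal to its annihilator. "Reciprocity" means that the local pairings of two global classes sum to zero.

### Quoted results

Besides standard duality and Faltings' theorems [F], we use the following.

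**(D)** Every element of $W_S$ is the class of some $\pi\in L^\times$ generating a prime ideal of $O_S$. This is Dirichlet's theorem for ray classes.

**(K)** Fix finitely many pairwise non-proportional binary linear forms $\ell_i$ over $L$. Suppose $S$ contains a certain finite set depending on $L$ and the forms. Given nonempty open sets $U_v\subset L_v^2$ for $v\in S$, there is $(u,s)\in O_S^2$, lying in every $U_v$, such that the $\ell_i(u,s)$ generate distinct nonzero prime ideals of $O_S$.

This is Kai's theorem [Ka], in the form recalled in [Zy, §2], after a linear change of variables. The primes can be made to avoid any finite set: add that set to $S$ and require the forms to be units there.

**(N)** Let $X,Y$ be $\mathbf F_p$-spaces of equal finite dimension, and let $\mathcal B\subset\operatorname{Hom}(X,Y)$ be a subspace. If $\dim\mathcal BX'\ge\dim X'$ for all subspaces $X'\subset X$, then $\mathcal B\otimes \mathrm M_j(\mathbf F_p)$ contains an isomorphism $X^j\to Y^j$ for some $j\geq 1$.

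This is the noncommutative rank theorem; see [IQS]. The finite field case follows from the case of $\bar{\mathbf F}_p$. Indeed, the largest $X'$ maximizing $\dim X'-\dim\mathcal BX'$ is Galois-stable, and a finite extension of $\mathbf F_p$ embeds in a matrix algebra over $\mathbf F_p$.

**(KL)** If $\operatorname{Hom}_{\bar K}(J,Z)=0$, some $\gamma\in G_K$ has no common eigenvalue on $V_pJ$ and $V_pZ$. By Khare–Larsen [KL, Theorem 1], the reductions admit no nonzero homomorphism at infinitely many primes. By Tate's theorem, a Frobenius element at such a prime works.

### Twists

An *$\mathcal O$-variety* is an abelian variety $B/L$ with an action of $\mathcal O$. For $d\in L^\times$, let $\chi_d:G_L\to\mu_p\subset\mathcal O^\times$ be the Kummer character. The twist $B^d$ has the same geometric points as $B$, with $\sigma$ acting as $\chi_d(\sigma)\sigma$. Thus $M=B[\lambda]=B^d[\lambda]$ does not depend on $d$.

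Any abelian variety $Y$ gives an $\mathcal O$-variety $Y\otimes\mathcal O\cong Y^{p-1}$. If $L'=L(d^{1/p})\ne L$, then $\operatorname{Res}_{L'/L}Y$ is isogenous to $Y\times(Y\otimes\mathcal O)^d$. Hence
$$\operatorname{rk}Y(L')-\operatorname{rk}Y(L)=\operatorname{rk}\,(Y\otimes\mathcal O)^d(L).\tag{1}$$

Let $\delta$ be the Kummer map for $\lambda$ on $B^d$, and put
$$\Lambda_v(d)=\delta(B^d(L_v))\subset H^1(L_v,M).$$
This is the unramified subgroup if $v\nmid p$ and $B^d$ has good reduction.

**Lemma 5.** *Suppose that $v\nmid p$, that $B$ has good reduction at $v$, and that $p\nmid v(d)$. Choose an inertia element $\tau$ with $\chi_d(\tau)=\zeta$.*

1. *$B^d(L_v)$ is the direct sum of $M^{G_v}$ and a uniquely $p$-divisible group.*
2. *For $m\in M^{G_v}$ we have $\delta(m)(\tau)=-m$. Thus $\Lambda_v(d)$ contains no nonzero unramified class.*
3. *$\lambda$ kills $H^1(L_v,B^d[p^\infty])$.*

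*Proof.* Inertia acts on $A=B^d[p^\infty]$ through $\chi_d$. Its invariants are $M$, which gives (1). If $\lambda m'=m$, then $\delta(m)(\tau)=(\zeta-1)m'=-m$. The first cohomology of inertia is $A/\lambda A=0$, so inflation–restriction gives (3). ∎

A *datum* is a finite set $S$, containing the places above $p$ and the bad places of $B$, together with classes $d_v\in W_v$ for $v\in S$. Its Selmer group is
$$\operatorname{Sel}=\{z\in H^1(L,M): z_v\in\Lambda_v(d_v)\text{ for }v\in S,\ z\text{ unramified outside }S\}.$$
The $d_v$ need not come from an $S$-unit. To *twist at* $q\notin S$ is to add $q$ to $S$, with $d_q$ a uniformizer.

## 3. Heights and local conditions

Let $h$ be the stable Faltings height. Call $L_v$ *large for $B$* if it has a subfield over which $B$ is defined and has split semi-abelian reduction, and over which $L_v$ has finite degree and ramification index divisible by $p$.

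When $M$ is constant, identify $H^1(L_v,M)$ with $W_v\otimes M$. Here $a\otimes m$ is the homomorphism sending $\sigma$ to $km$ if $\chi_a(\sigma)=\zeta^k$.

**Lemma 6.** *Suppose $M$ is constant. Take a datum such that, for every $v\in S$, the field $L_v$ is large for $B$ and $\chi_{d_v}$ is unramified and nontrivial. Put $\Lambda=\bigoplus_S\Lambda_v(d_v)$. For every subspace $N\subset M$,*
$$\dim(\Lambda\cap (W_S\otimes N))=\tfrac12\dim W_S\dim N+\frac{[L:\mathbf Q]}{\log p}\bigl(h(B)-h(B/N)\bigr).$$

*Proof.* Let $\phi_v:B^{d_v}(L_v)\to(B/N)^{d_v}(L_v)$ be the natural map. Then $\Lambda_v(d_v)\cap (W_v\otimes N)\cong\operatorname{coker}\phi_v$. By [S1, Lemma 3.8],
$$\#\operatorname{coker}\phi_v=\#N\cdot|\det\operatorname{Lie}\phi_v|_v^{-1}\cdot\frac{c_v((B/N)^{d_v})}{c_v(B^{d_v})},$$
where the determinant is computed on Néron models and $c_v$ is the Tamagawa number.

The last factor is $1$. Indeed, by Grothendieck's monodromy pairing [G], the component group $\Phi$ of $B/N$ is a quotient of the cocharacter lattice $X_*$ of its toric part. Largeness implies that Galois acts trivially and that the kernel lies in $pX_*$. After twisting, Frobenius acts by a primitive $p$th root of unity. The Tamagawa number is therefore $\#\Phi[\lambda]=\#(X_*/\lambda X_*)$, which depends only on the toric rank.

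Unramified twisting does not change the determinant factor. Faltings' isogeny formula [F, Lemma 5] gives
$$\sum_v\log|\det\operatorname{Lie}\phi_v|_v^{-1}=[L:\mathbf Q]\bigl(\tfrac12\log\#N+h(B)-h(B/N)\bigr).$$
Now use $\dim W_S=2\#S+[L:\mathbf Q]$. ∎

Call $B$ *minimal* if $h(B/N)\ge h(B)$ for every geometric subgroup $N\subset B[\lambda]$.

**Lemma 7.** *For geometric subgroups $N,N'\subset B[\lambda]$,*
$$h(B/(N+N'))+h(B/(N\cap N'))\le h(B/N)+h(B/N').\tag{2}$$
*Consequently there is a largest $N$ minimizing $h(B/N)$. Every $\mathcal O$-variety over $K$ is $\mathcal O$-isogenous over $K$ to a minimal one.*

*Proof.* Apply Lemma 6 over a suitable extension. The function $N\mapsto\dim(\Lambda\cap(W_S\otimes N))$ is supermodular, which gives (2). Thus minimizers are closed under sums.

By Faltings' finiteness theorem, we can choose $B$ of least height in its class of $\mathcal O$-varieties up to $K$-isogeny. Its largest minimizer $N$ is Galois-stable, so $h(B/N)\ge h(B)$. ∎

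## 4. The separation theorem

Let $J$ be the Jacobian of $y^p=f(x)$, with $\zeta$ acting by $y\mapsto\zeta^{-1}y$. If $e_1,\dots,e_r$ are the roots of $f$, then $J[\lambda]$ is spanned over $\mathbf F_p$ by $t_i=[(e_i,0)-\infty]$, with the single relation $\sum t_i=0$ [S2, §3]. For $x\in L$ with $d=f(x)\ne0$, we have
$$P_x=[(x,d^{1/p})-\infty]\in J^d(L).$$

If $\gamma\in G_K$ fixes $M=B[\lambda]$ pointwise, define $\theta\in\operatorname{End}M$ by $\theta(\lambda m')=(\gamma-1)m'$ for $m'\in B[\lambda^2]$.

**Theorem 8.** *Let $J$ be as above and let $B\ne0$ be an $\mathcal O$-variety, both over $K$. Suppose $\gamma\in G_K$ has no common eigenvalue on $V_pJ$ and $V_pB$, and that one of the following holds.*

**(A)** *The element $\gamma$ fixes every root of $f$ and every point of $M$, and $h(B/N)\ge h(B)$ for all $\theta$-stable $N\subset M$.*

**(B)** *We have $p=2$, both $J$ and $B$ are elliptic curves, and $\det(\gamma-1)\equiv2\pmod4$ on both Tate modules.*

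*Then there are a finite extension $L/K$ and $d\in L^\times$ with $J^d(L)$ infinite and $B^d(L)$ finite. With $[L:\mathbf Q]$ bounded, we can make $L(d^{1/p})/L$ ramify at a prime of arbitrarily large residue characteristic.*

The proof occupies §§4–6.

### Choice of the field

By the eigenvalue hypothesis, the group of $\gamma$-equivariant $\mathcal O$-maps $T_pJ\to B[p^\infty]$ is finite. Choose $n\ge1$ such that $\lambda^n$ kills it. Put
$$F_0=K(e_1,\dots,e_r,\mu_{p^2},J[\lambda^{n+1}],B[\lambda^{n+1}]).$$
In case (B), first replace $K$ by the fixed field of $\gamma$ in $K(B[2])$, and choose $n$ and $F_0$ to work for both $B$ and $B'=B/B[2]^\gamma$.

The element $\gamma$ is unipotent on the $\lambda$-torsion, so it has $p$-power order on $F_0$. It is nontrivial there by the choice of $n$. Let $L_0$ be its fixed field.

Let $S_0$ denote the places above a fixed finite set of rational primes containing $p$. Choose this set so that, outside $S_0$, $B$ has good reduction and $f$ is integral with unit discriminant.

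Choose a totally complex extension $L/L_0$, linearly disjoint from $F_0$, whose completions at $S_0$ are large for $B$ and contain $\sqrt{-1}$. It exists by weak approximation and Krasner's lemma. Disjointness is ensured by total ramification at an extra prime.

Put $F=F_0L$ and $\Gamma=\operatorname{Gal}(F/L)=\langle\gamma\rangle$. Let $L(c^{1/p})$ be the degree $p$ subextension of $F/L$, normalized by $\chi_c(\gamma)=\zeta$. Call a prime outside $S_0$ *split* or *inert* according to its behaviour in this subextension. The decomposition group $\Gamma_q$ of an inert prime is $\Gamma$. If $p=2$, then $-1\in\langle c\rangle$ modulo squares.

For any $d$, put
$$T=T_pJ^d,\qquad A=B^d[p^\infty],\qquad\mathcal H=\operatorname{Hom}_{\mathcal O[G_L]}(T,A),$$
where maps are continuous. The twists cancel in $\mathcal H$, and our choices give $\mathcal H[\lambda^{n+1}]=\mathcal H[\lambda^n]$. Hence **$\mathcal H$ is finite and killed by $\lambda^n$**. All of this persists over extensions of $L$ that are linearly disjoint from $F$.

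As $x\to\infty$ in $L_v$, the nonzero point $P_x$ tends to the origin. There are only finitely many local twists. So for sufficiently large $x\in L_v$,
$$P_x\text{ has infinite order and lies in }\lambda^nJ^{f(x)}(L_v).\tag{3}$$
Also $f(x)/x^r$ is a $p$th power for large $x$. Since $p\nmid r$, every class in $W_v$ is represented by $f(x)$ with $x$ arbitrarily large.

### From a first descent to the full descent

**Proposition 9.** *Let $x\in L$ and $d=f(x)\neq 0$. Let $S\supset S_0$, $Q$ and $\{w\}$ be disjoint finite sets of finite places. Assume:*

1. *Condition (3) holds on $S$. Outside $S$, the valuation of $d$ is prime to $p$ on $Q\cup\{w\}$ and zero elsewhere. The element $x$ has a pole at $w$ and reduces to a root of $f$ at each $\mathfrak p\in Q$. Write $t_{\mathfrak p}\in J[\lambda]$ for the corresponding point, using a fixed place of $\bar L$ above $\mathfrak p$.*
2. *For some $Q_0\subset Q$, the points $t_{\mathfrak p}$ define an isomorphism $\bigoplus_{Q_0}\mathbf F_p[\Gamma/\Gamma_{\mathfrak p}]\to J[\lambda]$.*
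3. *The following map is surjective:*
$$M^\Gamma\oplus\operatorname{Hom}_\Gamma(J[\lambda],M)\to\bigoplus_{Q}M^{\Gamma_{\mathfrak p}},\qquad(m,\psi)\mapsto(m+\psi(t_{\mathfrak p}))_{\mathfrak p}.$$
4. *No nonzero class in $H^1(L,M)$ is unramified outside $S\cup\{w\}$ and lies in $\Lambda_v(d)$ for all $v\in S\cup\{w\}$.*

*Then $J^d(L)$ is infinite and $B^d(L)$ is finite.*

*Proof.* The first assertion follows from (3). Let $\kappa\in H^1(L,T)$ be the Kummer class of $P_x$. Reduction is injective on $J[\lambda]$ outside $S$. So Lemma 5 shows that $\kappa_w=0$, and that $\kappa_{\mathfrak p}$ is the Kummer class of $t_{\mathfrak p}$ for $\mathfrak p\in Q$.

Let $\Sigma\subset H^1(L,A)$ consist of the classes that vanish in $H^1(L_v,B^d)$ for every $v\notin Q$. It contains $B^d(L)\otimes\mathbf Q_p/\mathbf Z_p$. It suffices to prove
$$\Sigma=\mathcal H\kappa:=\{\varphi_*\kappa:\varphi\in\mathcal H\}.$$

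*Step 1: $\mathcal H\kappa\subset\Sigma$.* The class $\varphi_*\kappa$ vanishes at $w$. It vanishes on $S$ by (3), because $\lambda^n\varphi=0$. At every other finite place outside $Q$ it is unramified, and hence satisfies the local condition.

*Step 2: $\Sigma[\lambda]\subset\mathcal H\kappa$.* An element of $\Sigma[\lambda]$ comes from some $z\in H^1(L,M)$ with $z_v\in\Lambda_v(d)$ for $v\notin Q$.

View $\psi\in\operatorname{Hom}_\Gamma(J[\lambda],M)$ as the map $t\mapsto\psi(\lambda^{-1}t\bmod T)$ on $T$. For $m\in M^\Gamma$, the class $\delta(m)+\psi_*\kappa$ satisfies the same local conditions as $z$. At $\mathfrak p\in Q$, its value on the inertia element of Lemma 5 is $-m-\psi(t_{\mathfrak p})$.

By hypothesis 3, we can subtract such a class to make $z$ unramified on $Q$. The difference is zero by hypothesis 4. Since $\delta(m)$ vanishes in $H^1(L,A)$, the claim follows.

*Step 3: if $\varphi_*\kappa$ vanishes locally on $Q_0$, then $\varphi\in\lambda\mathcal H$.* Push out the sequence $0\to T\to\lambda^{-1}T\to J[\lambda]\to0$ along $\varphi$, obtaining
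$$0\to A\to\mathcal E\to J[\lambda]\to0,\qquad\mathcal E=(A\oplus\lambda^{-1}T)/\{(\varphi(t),-t):t\in T\}.$$
The local connecting map sends $t_{\mathfrak p}$ to $\varphi_*\kappa_{\mathfrak p}=0$. So $t_{\mathfrak p}$ has a lift fixed by the decomposition group. An inertia element acts on $\mathcal E$ as $\zeta$, so this lift lies in $\mathcal E[\lambda]$.

Since $\lambda^n\varphi=0$, the group $\mathcal E[\lambda]$ lies in the image of $A[\lambda^{n+1}]\oplus(\lambda^{-1}T/\lambda^nT)$. On this module $G_F$ acts by the scalar character $\chi_d$. Hence $G_F$ acts trivially on $\mathcal E[\lambda]$, which is therefore an $\mathbf F_p[\Gamma]$-module.

By hypothesis 2, the lifts define an equivariant section $J[\lambda]\to\mathcal E[\lambda]$. The extension splits, so $\varphi$ extends equivariantly to $\lambda^{-1}T$. Equivalently, $\varphi\in\lambda\mathcal H$.

*Step 4: induction.* Let $z\in\Sigma$. By induction on the power of $\lambda$ killing $z$, we may write $\lambda z=\varphi_*\kappa$. This class vanishes locally on $Q$ by Lemma 5(3). Step 3 gives $\varphi=\lambda\varphi'$. Then $z-\varphi'_*\kappa\in\Sigma[\lambda]\subset\mathcal H\kappa$. ∎

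## 5. Proof of Theorem 8 in case (A)

**Lemma 10.** *Let $W$ be a symplectic $\mathbf F_p$-space of dimension $2a$, and let $\Lambda\subset W\otimes M$ be a subspace. Suppose that*
$$\dim(\Lambda\cap(W\otimes N))\le a\dim N$$
*for all $N\subset M$, with equality for $N=M$. Then, for some $k\geq 1$, there is a Lagrangian $V\subset W^k$ with $(V\otimes M)\cap\Lambda^k=0$.*

*Proof.* Let $\mathcal B=\operatorname{Hom}(\mathbf F_p^a,W)$ act from $M^a$ to $(W\otimes M)/\Lambda$. Given $X'\subset M^a$, let $N$ be the span of the coordinates of its elements. Then $\mathcal BX'$ is the image of $W\otimes N$, so
$$\dim\mathcal BX'\ge a\dim N\ge\dim X'.$$
Taking annihilators shows that $\Lambda^\perp\subset W\otimes M^*$ satisfies the same hypotheses as $\Lambda$. The inequality in (N) also holds for the diagonal action of $\mathcal B$ on the direct sum of these two systems: intersect with one summand and project to the other.

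Thus (N) gives $U\subset W^j$ such that $U\otimes M$ is complementary to $\Lambda^j$ and $U\otimes M^*$ is complementary to $(\Lambda^\perp)^j$. In particular,
$$(U\otimes M)\cap\Lambda^j=(U^\perp\otimes M)\cap\Lambda^j=0.\tag{4}$$

The dot product on $\mathbf F_p^4$ has a totally isotropic plane $\Pi$. So $W^j\otimes\Pi$ is Lagrangian in $W^{4j}$. Choose a Lagrangian $V$ meeting it exactly in $U\otimes\Pi$. The image of $V$ modulo $W^j\otimes\Pi$ is $U^\perp\otimes(\mathbf F_p^4/\Pi)$. Applying (4) first to this quotient and then to the subspace gives $(V\otimes M)\cap\Lambda^{4j}=0$. ∎

In case (A), $M$ is constant over $L$. At a prime $q\notin S_0$ where we twist, Lemma 5 and the formula $\delta(\lambda m')(\sigma)=\chi_{d_q}(\sigma)\sigma m'-m'$ give
$$\Lambda_q(d_q)=\{d_q\otimes m-c\otimes\theta m:m\in M\}.\tag{5}$$
If $q$ is split, this is $d_q\otimes M$.

**Step 1: an inequality for the local conditions.** Start with the datum on $S_0$ from Lemma 6. Put
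$$\nu(N)=\dim(N+\theta N)-\dim N=\dim N-\dim(N\cap\theta^{-1}N).$$
At an inert prime, (5) meets $W_q\otimes N$ in dimension $\dim N-\nu(N)$.

Twist at sufficiently many inert primes, including at least one prime $q_1$. Write $W=W_S$, $\dim W=2a$ and $\Lambda=\bigoplus_S\Lambda_v(d_v)$. Then
$$\dim(\Lambda\cap(W\otimes N))\le a\dim N-2\nu(N)\tag{6}$$
for all $N$, with equality for $N=M$. For $\nu(N)=0$, this follows from Lemma 6 and the height hypothesis. For $\nu(N)>0$, it holds once enough primes have been added.

**Step 2: a transverse Lagrangian containing $c$.** The class $c\in W$ is nonzero, and $(c,c)_S=0$ by reciprocity. The space $W'=c^\perp/\langle c\rangle$ is symplectic. For $p=2$, this uses $(y,y)=(y,-1)$ and $-1\in\langle c\rangle$.

Let $\Lambda'$ be the image of $\Lambda\cap(c^\perp\otimes M)$ in $W'\otimes M$. By (5) at $q_1$, we have $\Lambda\cap(c\otimes M)=0$, and pairing with $c$ maps $\Lambda$ onto $M$. Hence $\dim\Lambda'=(a-1)\dim M$.

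For $N\subset M$, consider $I=\Lambda\cap(W\otimes N+c\otimes M)$. If $z_0+c\otimes m\in I$ with $z_0\in W\otimes N$, its component at $q_1$ shows that $m\in N+\theta N$. So (6) gives
$$\dim I\le a\dim N-\nu(N).$$
Pairing with $c$ maps $I$ onto a space containing $N\cap\theta^{-1}N$, as one sees from elements supported at $q_1$. The kernel is isomorphic to $\Lambda'\cap(W'\otimes N)$. This intersection therefore has dimension at most $(a-1)\dim N$.

Apply Lemma 10 to $(W',\Lambda')$ and pull back. We obtain a Lagrangian $V\subset W^k$ containing $\langle c\rangle^k$, with $(V\otimes M)\cap\Lambda^k=0$.

Replace $L$ by a degree $k$ extension in which $S$ splits completely, and pull back the datum. The extension is disjoint from $F$ because $q_1$ is inert. The pair $(W,\Lambda)$ becomes $(W^k,\Lambda^k)$.

Twist at further primes until $O_S$ is a principal ideal domain and (K) applies to the forms $s$ and $u-e_is$. At each new prime, enlarge $V$ by the unramified line. By Lemma 5, we now have a Lagrangian $V\subset W_S$ with
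$$c\in V,\qquad(V\otimes M)\cap\Lambda=0.\tag{7}$$

**Step 3: making the Selmer group zero.** For a finite set $R$ of additional split primes with uniformizers $d_q$, put
$$\mathcal V_R=\{b\in O_{S\cup R}^\times/p:\ b_q\in\langle d_q\rangle\text{ for all }q\in R\}.$$
We construct $R$ so that $\mathcal V_R$ maps isomorphically onto $V$.

For $R=\varnothing$, the map to $W_S$ is injective by class field theory, since $O_S$ is principal. Its image is Lagrangian by reciprocity and the unit theorem.

Suppose that $\mathcal V_R$ maps isomorphically onto a Lagrangian $V_R\ne V$. Pick $y\in V\setminus V_R$. By (D), choose $\pi$ with class $y$ on $S$ and trivial class on $R$, generating a prime $q$ of $O_{S\cup R}$. By reciprocity, $b\in\mathcal V_R$ is a $p$th power at $q$ exactly when $(b,y)_S=0$. In particular $q$ is split, since $c,y\in V$.

Set $d_q=\pi$. Then $\mathcal V_{R\cup\{q\}}$ maps isomorphically onto the Lagrangian
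$$\langle y\rangle\oplus(V_R\cap y^\perp),$$
which meets $V$ in a larger subspace than $V_R$ does. After finitely many steps, $V_R=V$.

By (5) and (7), the datum on $S\cup R$ has $\operatorname{Sel}=0$. Rename this set $S$.

**Step 4: specialization.** By (D), choose $b$ with trivial class on $S$, generating a prime $q_0$ of $O_S$. Reciprocity shows that $q_0$ is split and $(b,b)_{q_0}=0$. Twist at $q_0$ with $d_{q_0}=b$. The datum on $S^+=S\cup\{q_0\}$ has Selmer group $b\otimes M$.

For $v\in S^+$, choose $x_v$ with $f(x_v)$ in the class $d_v$. Take it so large that (3) holds near $x_v$ and all $1-e_i/x_v$ are $p$th powers. Choose $u_v\in L_v^\times$ with
$$(b,u_{q_0}/x_{q_0})_{q_0}\ne0,\qquad\sum_{v\in S^+}(c,u_v)_v\ne0.$$
The second condition can be arranged at a place above $q_1$.

Apply (K) with $(u,s)$ close to $(u_v,u_v/x_v)$ on $S^+$. Let $w$ be the prime generated by $s$, and $\mathfrak p_i$ the prime generated by $u-e_is$. By reciprocity, every $\mathfrak p_i$ is inert and $b$ is not a $p$th power at $w$.

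Put $x=u/s$ and $Q=\{\mathfrak p_1,\dots,\mathfrak p_r\}$. We check the hypotheses of Proposition 9 for $S^+$.

Hypothesis 1 holds because $d=s^{-r}\prod(u-e_is)$. Hypothesis 2 holds with $Q_0=\{\mathfrak p_1,\dots,\mathfrak p_{r-1}\}$. For hypothesis 3, the maps $\psi$ give all vectors in $M^r$ with sum zero. The diagonal is a complement because $p\nmid r$.

Finally, let $z$ be a class as in hypothesis 4. Its pairing with $b$ vanishes at every place other than $w$, and hence also at $w$. Thus $z$ is unramified at $w$. It follows that $z\in b\otimes M$, and $z_w=0$ by Lemma 5. Since $b$ is nontrivial at $w$, we get $z=0$.

Proposition 9 proves case (A). The last assertion of Theorem 8 holds because $w$ can avoid any finite set. ∎

## 6. Proof of Theorem 8 in case (B)

Here $f$ has an irreducible quadratic factor, so (K) does not apply directly. We will apply it to $x^2$, and let $x$ generate a quadratic extension.

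The determinant condition implies that $\gamma$ has order two on each of $J[2]$, $B[2]$ and $B'[2]$. All three have splitting field $L(\sqrt c)$. After a translation,
$$f(x)=(x-a)(x^2-\Delta),\qquad\Delta\in cL^{\times2}.$$
We use the forms
$$s,\qquad u,\qquad u-a^2s,\qquad u-\Delta s,\tag{8}$$
omitting the third if $a=0$.

Choose $S\supset S_0$ so that $O_S$ is principal, (K) applies to these forms, and the nonzero elements among $a,\Delta,a^2-\Delta$ are $S$-units. Start with $d_v=1$ on $S$.

**Step 1: the isogeny Selmer groups.** Let $\phi:B\to B'$ be the $2$-isogeny and $\hat\phi$ its dual. A datum defines groups $\operatorname{Sel}_\phi$ and $\operatorname{Sel}_{\hat\phi}$ in $L^\times/2$, using the Kummer images of the twisted isogenies on $S$ and unramified conditions elsewhere. Their local conditions annihilate each other.

Both groups contain $c$, the Kummer class of the rational point of order two. Interchanging $B$ and $B'$ if necessary, assume $\dim\operatorname{Sel}_\phi\le\dim\operatorname{Sel}_{\hat\phi}$.

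By Lemma 5(1), twisting at an inert prime gives the local condition $\langle c\rangle$ for both isogenies. It therefore changes neither group. Twisting at a split prime gives a ramified line for each isogeny.

Suppose $\operatorname{Sel}_\phi\ne\langle c\rangle$. Choose $b\in\operatorname{Sel}_\phi$ and $b'\in\operatorname{Sel}_{\hat\phi}$ outside $\langle c\rangle$. By Chebotarev, there is a split prime $q$ where both are nonsquares. Twist there.

Reciprocity with $b'$ forces each element of the new $\operatorname{Sel}_\phi$ to be unramified, hence trivial, at $q$. The same holds with the roles reversed. So both dimensions drop by exactly one. Repeating, we reach $\operatorname{Sel}_\phi=\langle c\rangle$.

Write $M_0=M^\Gamma=\{0,m_0\}$. For $z\in H^1(L,M)$, let $\bar z$ be its image in $H^1(L,M/M_0)=L^\times/2$. The map $z\mapsto\bar z$ is now injective on $\operatorname{Sel}$. Indeed, its kernel is the image of $\operatorname{Sel}_\phi$, and $c$ maps to zero in $H^1(L,M)$. This remains true after twisting at inert primes.

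**Step 2: a one-dimensional Selmer group.** Twisting at one inert prime if necessary, arrange $\sum_S(c,d_v)_v\ne0$. By (D), choose $\pi$ with classes $d_v$ on $S$, generating a prime $q$. It is inert by reciprocity. Twist there with $d_q=\pi$. Now $\operatorname{Sel}$ is the $2$-Selmer group of $B^\pi$, and it contains $\delta(m_0)\ne0$.

At an inert prime $q$, the unramified subgroup of $H^1(L_q,M)$ is $M/M_0$, of order two. An unramified class $z$ generates it exactly when $\bar z$ is a nonsquare at $q$.

If $\dim\operatorname{Sel}>1$, take $0\neq z\in\operatorname{Sel}$ and twist at an inert prime where $\bar z$ is a nonsquare. By reciprocity with $z$ and Lemma 5, the new Selmer group is the kernel of localization at that prime on the old one. Its dimension is smaller by one. We therefore reach
$$\operatorname{Sel}=\langle z_0\rangle,\qquad\bar z_0\text{ nontrivial}.$$

We also have
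$$\Lambda_v(-d_v)=\Lambda_v(d_v)\qquad(v\in S).\tag{9}$$
On $S_0$ and at the split twisting primes, $-1$ is a square. At the other initial places, both sides are the unramified subgroup. At an inert twisting prime, changing the sign changes the generator $\delta(m_0)$ by the image of $-1\in\langle c\rangle\subset H^1(L_v,M_0)$. That image is zero.

**Step 3: a quadratic extension.** For $v\in S$, choose $x_v$ with $f(x_v)$ in the class $d_v$. Take it so large that (3) holds near $\pm x_v$ and that $1\pm a/x_v$ and $1-\Delta/x_v^2$ are squares.

Both $c$ and $\bar z_0$ are nonzero in $W_S$, since $O_S$ is principal. Choose $(u_v)$ pairing nontrivially with both.

Apply (K) to (8), with $(u,s)$ close to $(u_v,u_v/x_v^2)$. All the values (8) have the square class of $u_v$ at each $v\in S$. By reciprocity, each prime they generate is inert, and $z_0$ is nonzero there.

Put $L_1=L(x)$, where $x^2=u/s$. This extension splits on $S$ and ramifies exactly at $(u)$ and $(s)$. In particular, it is disjoint from $F$. Let $w$ be its prime above $(s)$, and let $\operatorname{Sel}_1$ be the Selmer group of the datum pulled back to $L_1$.

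We claim that **localization at $w$ is injective on $\operatorname{Sel}_1$**. Otherwise its kernel contains a nonzero class $z$ fixed by the group $G=\operatorname{Gal}(L_1/L)$ of order two. Compare the exact sequence
$$0\to H^1(G,M_0)\to H^1(L,M)\to H^1(L_1,M)^G\to H^2(G,M_0)$$
with its local version at $w$. The outer terms are the same, because $(s)$ ramifies in $L_1$ and is inert in $L(\sqrt c)$.

Since $z_w=0$, the class $z$ descends to some $y\in H^1(L,M)$. After adjusting by $H^1(G,M_0)$, we may assume that $y$ vanishes at $(s)$. Then $y$ satisfies all the conditions defining $\operatorname{Sel}$, except possibly at $(u)$. Reciprocity with $z_0$ shows that it is unramified there too. Thus $y\in\langle z_0\rangle$. Its vanishing at $(s)$ gives $y=0$, a contradiction.

**Step 4: Proposition 9 over $L_1$.** Put $d=f(x)$. At the places above $v\in S$, its class is $\pm d_v$. By (9), it gives the prescribed local conditions.

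Outside $S$, it has a pole of order three at $w$ and exactly two zeros, both simple:

- The zero $\mathfrak p_1$ of $x-a$ has residue degree one over $(u-a^2s)$, so $\Gamma_{\mathfrak p_1}=\Gamma$.
- The zero $\mathfrak p_2$ of $x^2-\Delta$ has residue degree two over $(u-\Delta s)$, since $\Delta$ is a nonsquare there. Thus $\Gamma_{\mathfrak p_2}=\Gamma^2$.

This gives hypothesis 1, with $Q=\{\mathfrak p_1,\mathfrak p_2\}$. The point $t_{\mathfrak p_2}$ freely generates $J[2]$ over $\mathbf F_2[\Gamma/\Gamma^2]$, which gives hypothesis 2.

We have $t_{\mathfrak p_1}=(1+\gamma)t_{\mathfrak p_2}$. The image in hypothesis 3 therefore contains $((1+\gamma)m,m)$ for all $m\in M$, as well as $(m_0,m_0)$. These span $M_0\oplus M$.

Finally, let $z$ be as in hypothesis 4. The restriction of $z_0$ generates the unramified subgroup at $w$, so reciprocity makes $z$ unramified there. Thus $z\in\operatorname{Sel}_1$, and $z_w=0$ by Lemma 5. Step 3 gives $z=0$.

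Proposition 9 applies. Finiteness of $B^d(L_1)$ is unaffected by interchanging $B$ and $B'$, and $(s)$ can avoid any finite set. This completes the proof of Theorem 8. ∎

## 7. Proofs of the main results

Suppose Theorem 8 applies with $B$ $\mathcal O$-isogenous to $Z\otimes\mathcal O$, and put $L'=L(d^{1/p})$. The rank of $J$ grows in $L'/L$, since $J^d(L)\subset J(L')$ meets $J(L)$ only in $\lambda$-torsion. The rank of $Z$ does not grow, by (1).

In fact we can arrange $Z(L')=Z(L)$. Choose the ramified prime to be good for $Z$, with residue characteristic greater than $[L':\mathbf Q]+1$. For $P\in Z(L')$ and $\sigma\in\operatorname{Gal}(L'/L)$, the point $\sigma P-P$ is torsion. It lies in the kernel of reduction at that prime, which is torsion-free. Hence $\sigma P=P$.

**Proof of Theorem 2.** Enlarging $Z$ and $K$, assume $Z\ne0$ and $\zeta\in K$. By Lemma 7, choose a minimal $B$ that is $\mathcal O$-isogenous to $Z\otimes\mathcal O$. Enlarge $K$ again so that $B[\lambda]$ and the roots of $f$ are rational. Choose $\gamma$ by (KL) and apply Theorem 8(A). ∎

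**Proof of Corollary 3.** Let $J$ be a geometrically simple superelliptic Jacobian. Over a finite extension, write
$$X\sim J^a\times X',\qquad Y\sim J^b\times Y',\qquad\operatorname{Hom}_{\bar K}(J,X'\times Y')=0.$$
Apply Theorem 2 to $Z=X'\times Y'$. Comparing rank growth in $L'/L$ gives $a=b$.

Over $\bar K$, every simple abelian variety of dimension one or two is isogenous to the Jacobian of $y^2=f(x)$ with $\deg f=3$ or $5$. Under the last hypothesis of the corollary, we therefore have $Y\sim X\times Y''$ over some finite extension. The variety $Y''$ has rank zero over every further finite extension. Thus $Y''=0$, since a nonzero abelian variety has a nontorsion algebraic point. ∎

**Proof of Theorem 1.** By Corollary 3, a variety rank-equivalent to $E$ is an elliptic curve. So it suffices to prove the second assertion. By Theorem 2, we may assume that $E$ and $Y$ are isogenous over $\bar K$ but not over $K$.

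If they have complex multiplication by a field $k$, we may assume $k\subset K$. Indeed, both Tate modules have trace zero outside $G_{Kk}$. An isogeny over $Kk$ would therefore give equal traces on $G_K$, and hence an isogeny over $K$ by Faltings.

Now $G_K$ acts on the one-dimensional $\operatorname{End}^0(E)$-space $\operatorname{Hom}^0_{\bar K}(E,Y)$ by a nontrivial character $\varepsilon$, of order dividing $4$ or $6$. Enlarge $K$ so that $\varepsilon$ has prime order. The curves remain non-isogenous.

*Case 1: $\varepsilon$ has order three.* Take $p=3$, so that $k=\mathbf Q(\zeta)$. After $K$-isogenies, both curves have complex multiplication by $\mathcal O$, and have equations $y^2=x^3+D$.

Adjoin square roots of the two constants $D$. This leaves $\varepsilon$ nontrivial and makes both $\lambda$-torsion groups constant. Interchanging coordinates presents $J=E$ as $y^3=x^2-D$, with rational roots on the right.

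The variety $Y\otimes\mathcal O$ is $\mathcal O$-isogenous to $B=Y\times Y$, with $\zeta$ acting as $(\zeta,\zeta^{-1})$. This $B$ is minimal. Indeed, the largest minimizer $N$ in Lemma 7 is stable under the automorphism $(1,-1)$. It is therefore a product of subgroups of $Y[\lambda]$, and $B/N\cong Y\times Y$.

By Faltings, some $\gamma$ has different traces on $V_3E$ and $V_3Y$. Its determinants agree, so it has no common eigenvalue on them. Theorem 8(A) applies.

*Case 2: $\varepsilon$ has order two.* Take $p=2$, so that $V_2Y\cong V_2E\otimes\varepsilon$. Cubing an element outside $\ker\varepsilon$ gives $\gamma_0$ that is unipotent on $E[2]$ and has $\varepsilon(\gamma_0)=-1$.

Let $H=\ker\varepsilon\cap G_{K(E[2])}$. By Faltings, the image of $H$ spans the commutant of $\operatorname{End}(E)$ in $\operatorname{End}(V_2E)$. This commutant contains $\gamma_0^{-1}$. Hence some $\gamma\in\gamma_0H$ has nonzero trace $t$ on $V_2E$.

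Its eigenvalues on $V_2Y$ are the negatives of those on $V_2E$, so there is no common eigenvalue. The two values of $\det(\gamma-1)$ are even. They differ by $2t$, which is divisible by $4$. If both are $2$ modulo $4$, apply Theorem 8(B) with $J=E$ and $B=Y$.

Otherwise, $(\gamma-1)/2$ has integral trace and determinant on both spaces. It thus preserves a lattice in each. Call such lattices *admissible*. They correspond to isogenous curves, defined over finite extensions fixed by $\gamma$, whose $2$-torsion is fixed by $\gamma$. Take $J$ to be any such curve isogenous to $E$.

To choose $B$, use the tree of homothety classes of lattices in $V_2Y$. By Lemma 7, it has a minimal vertex $B_0$. Inequality (2), applied to two distinct subgroups of order two, says that $h$ is convex along geodesics. So $h$ is nondecreasing along geodesics starting at $B_0$.

Let $B$ be an admissible vertex nearest to $B_0$. If $N\subset B[2]$ is a $\theta$-stable line, then the neighbour $B/N$ is admissible. It is therefore farther from $B_0$, and $h(B/N)\ge h(B)$. For $N=0$ or $B[2]$, the heights are equal. Theorem 8(A) applies over a finite extension fixed by $\gamma$. ∎

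**Proof of Corollary 4.** Suppose the curves are not $K$-isogenous. Take $L'/L$ as in Theorem 1 and $P\in E(L')\setminus E(L)$. The field $K(P)$ lies in $L'$ but not in $L$. Since $Y(L')=Y(L)$, it does not belong to $\mathcal L(Y)$.

Also $L'=L\cdot K(P)$. By the last assertion of Theorem 8, we can therefore make $K(P)/K$ ramify at primes of arbitrarily large residue characteristic. This gives infinitely many fields in $\mathcal L(E)\setminus\mathcal L(Y)$. ∎
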